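\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\newcommand{\RR}{\mathbf R}
\newcommand{\NN}{\mathbf N}
\newcommand{\nn}{\mathbf n}
\newcommand{\vv}{\mathbf v}
\newcommand{\e}{\mathrm e}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\cg}{\mathfrak g}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\hL}{\hat L}

\title{A normal form for closed and conical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

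\begin{document}

\begin{abstract}
We find the phase portrait of mean curvature flow near any closed or asymptotically conical shrinker. Modulo translations and dilations, and in the topology of local $C^2$ convergence, the flow is conjugate to the product of a linear expansion, a flow on the kernel of the Jacobi operator, and a linear contraction that is the same for every shrinker.

For closed shrinkers other than spheres, Colding and Minicozzi showed that the hypersurfaces that never flow away lie in a graph of positive codimension. The normal form identifies this set, in the conical case as well. When the shrinker is integrable, it is a Lipschitz submanifold whose codimension is exactly the index.
\end{abstract}

\maketitle

\section{Introduction}

A hypersurface in $\RR^{n+1}$ moves by mean curvature flow (MCF) when its velocity is $-H\nn$, where $\nn$ is the unit normal and $H=\operatorname{div}\nn$. Magnifying at the parabolic rate around a point of space-time gives the rescaled MCF
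\[
x_t=\Big(\frac{\langle x,\nn\rangle}{2}-H\Big)\nn ,
\]
which is the negative gradient flow of $F(M)=\int_M\e^{-|x|^2/4}$. Its rest points are the shrinkers, and these model the singularities of MCF. At a shrinker $\Sigma$ the linearized flow is $u_t=Lu$, where
\[
L=\Delta-\tfrac12\langle x,\nabla\,\cdot\,\rangle+|A|^2+\tfrac12 .
\]

Colding and Minicozzi \cite{CM2} proved the following for a closed embedded shrinker that is not a sphere. There is a $C^{2,\alpha}$ neighborhood $\cO$, and a subset $W$ of a graph of positive codimension, so that every flow starting in $\cO\setminus W$ leaves the orbit of $\cO$ under rigid motions and dilations. This bounds $W$ from one side. It does not say what $W$ is, or how the other flow lines are arranged, and it requires compactness. We address these three points.

\subsection{Dynamics near a closed or conical shrinker}

Throughout, $\Sigma^n\subset\RR^{n+1}$ is a smooth, connected, properly embedded shrinker, not a hyperplane, that is \emph{closed or asymptotically conical}. The latter means that, as $t\uparrow0$, $\sqrt{-t}\,\Sigma$ converges smoothly away from the origin, with multiplicity one, to a cone with smooth link.

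Fix $\alpha\in(0,1)$ and put $\rho=(1+|x|^2)^{1/2}$. Let $C^{k,\alpha}_\gamma$ be the space of functions $u$ on $\Sigma$ with $\rho^{-\gamma}u$ in $C^{k,\alpha}$ of the metric $\rho^{-2}g$. Our phase space is
\[
E=C^{2,\alpha}_1 ,
\]
and a small $u\in E$ stands for its graph $\Sigma_u=\{x+u(x)\nn(x)\}$. If $\Sigma$ is closed, then $E=C^{2,\alpha}(\Sigma)$, as in \cite{CM2}. If $\Sigma$ is conical, then $u$ may grow linearly, so the cone is free to vary. In that case MCF means the solution with bounded curvature on compact time intervals; see \cite{CY} for uniqueness.

Orthogonality will refer to $L^2(\e^{-|x|^2/4})$. Let $\cg$ be the span of $H$ and the functions $\langle\vv,\nn\rangle$, $\vv\in\RR^{n+1}$, and let $P_\cg$ be the projection onto it. By \cite{CM1}, $LH=H$ and $L\langle\vv,\nn\rangle=\frac12\langle\vv,\nn\rangle$. The \emph{index} $I$ is the number of positive eigenvalues of $L$ on $\cg^\perp$, and $N=\dim\ker L$. By \cite{CM1}, $I>0$ unless $\Sigma$ is a sphere. We call $\Sigma$ \emph{integrable} if it lies in a $C^1$ family of shrinkers in $E$ with $N$ parameters whose variation fields span $\ker L$. This holds when every element of $\ker L$ comes from a rotation.

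To divide out translations and dilations, we use the \emph{normalized flow}
\begin{equation}\label{e:norm}
x_t=\Big(\big\langle \tfrac x2+\vv,\nn\big\rangle-(1+\ell)H\Big)\nn ,
\end{equation}
where $\ell(t)\in\RR$ and $\vv(t)\in\RR^{n+1}$ are chosen so that the graph function satisfies $P_\cg u_t=-P_\cg u$. Its flow lines are the mean curvature flows, recentered, rescaled and reparametrized in time; see \eqref{e:MCF}.

Let $D^k$ denote a closed ball about $0$ in $\RR^k$, and let $Q=[-1,1]^{\NN}$ be the Hilbert cube.

\begin{Thm}\label{t:main}
There is a bounded neighborhood $\cU$ of $0$ in $E$ that is compact in the $C^2_{loc}$ topology, and a homeomorphism for that topology
\[
h:\cU\to D^I\times D^N\times Q,\qquad h(0)=0,
\]
that takes the normalized flow to
\begin{equation}\label{e:model}
(\xi,c,z)\mapsto(\e^t\xi,\ \varphi_t(c),\ \e^{-t}z).
\end{equation}
Here $\varphi_t$ is the flow of a Lipschitz vector field on $\RR^N$ that vanishes at $0$. If $\Sigma$ is integrable, then $\varphi_t$ is the identity on $D^N$.
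\end{Thm}

That is, $h$ matches the orbit segments in $\cU$ with those of \eqref{e:model} in $D^I\times D^N\times Q$, and it preserves the time parameter. In particular, the local dynamics at an integrable shrinker depends only on $I$ and $N$. It does not depend on the dimension, the rest of the spectrum, or whether $\Sigma$ is compact.

Let $\cG$ be the group generated by rigid motions and dilations, and set
\[
S=\{c\,|\,\varphi_t(c)\in D^N\text{ for all }t\ge0\}.
\]

\begin{Thm}\label{t:W}
There are open neighborhoods $\cO'\subset\cO$ of $0$ in $E$ with the following property. Let $W$ be the set of $u\in\cO'$ whose MCF stays in the $\cG$-orbit of $\cO$ until its first singular time. Then:
\begin{enumerate}
\item $W=\cO'\cap h^{-1}(\{0\}\times S\times Q)$.
\item There is a splitting $E=E_1\oplus E_2$ with $\dim E_1=I$, in which $\cO'=\cO_1\times\cO_2$, so that $W$ lies in the graph of a Lipschitz map $\cO_2\to\cO_1$. Near $0$, $W$ contains a Lipschitz graph of codimension $I+N$.
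\item If $\Sigma$ is integrable, then $W$ is the whole graph over $\cO_2$. Thus it is a Lipschitz submanifold of codimension exactly $I$.
\item A flow starting in $W$ first becomes singular at a single point. The rescaled flow about that point converges, with multiplicity one, to a shrinker near $\Sigma$.
\end{enumerate}
\end{Thm}

As in the proof in \cite{CM2}, we follow the entire MCF, adjusting center and scale along the way. For closed $\Sigma$, part (2) contains the main theorem of \cite{CM2}, whose proof uses only the eigenvalues of $L$ above $1$.

For example, Figueiredo \cite{F} has shown, with computer assistance, that the Jacobi fields of Angenent's torus all come from rotations, and that $I=n(n+3)/2$ for $2\le n\le10$. So, near the shrinking torus in $\RR^3$, $W$ is a submanifold of codimension exactly five.

The theorems have limits. We make no claim about conjugacy in the norm topology of $E$. We do not treat cylindrical ends, or closed hypersurfaces near a noncompact shrinker. Without integrability, we reduce $W$ to the finite dimensional set $S$, but we do not compute $S$.

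Stable manifolds for shrinking curves go back to Epstein--Weinstein \cite{EW}. For closed shrinkers, Sun--Xue \cite{SX1} constructed Lipschitz stable, center and unstable manifolds of the rescaled flow. They noted that the manifold structure of $W$ was unknown, and that the group could be incorporated in their analysis. That departing flows do not return is proved in \cite{CM3}. For conical shrinkers, \cite{CCMS} and \cite{SX2} perturb the singularity away, while \cite{LZ} and \cite{CLSZ} construct closed flows that form it. Ghosh \cite{G} develops a linear Fredholm theory aimed at the codimension of such singularities.

Theorem \ref{t:main} is a theorem of Hartman--Grobman type. For semilinear parabolic equations, such theorems were proved by Lu \cite{Lu} and Bates--Lu \cite{BL} using growing spectral gaps. Liu--Lu--Shi \cite{LLS} recently treated the Navier--Stokes equation on the three-torus. See also the partial linearization in \cite{AG}. Here the equation is quasilinear, the domain may be noncompact, and we assume nothing about gaps.

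\subsection{The idea behind the normal form}

The classical proof linearizes the contracting directions by running the flow backwards, which is impossible here. We use instead that the flow is smoothing. A neighborhood in the contracting directions, with its weak topology, is a Hilbert cube. After any positive time the flow maps it injectively onto a negligible subset, and such subsets can be moved onto one another by homeomorphisms of the whole cube. Doing this infinitely often conjugates any two such contractions.

Section \ref{s:cube} proves this abstractly. Its tools are Klee's trick \cite{Kl} and a version with parameters of the controlled unknotting in \cite{AM}, \cite{AC}. Earlier, Edelstein \cite{Ed} embedded contracting semiflows into a radial flow on the cube. Sections \ref{s:flow} and \ref{s:fol} find an invariant cube for MCF and prove Theorem \ref{t:main}. Section \ref{s:group} proves Theorem \ref{t:W}.

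\section{Contractions of the Hilbert cube}\label{s:cube}

In this section, $B$ is a compact metric space with a continuous flow $f_t$, $t\in\RR$. Put $X=B\times Q$, $Q^\circ=(-1,1)^\NN$ and $X^\circ=B\times Q^\circ$. A \emph{fiber metric} is a continuous function on the pairs of points in a common fiber $\{b\}\times Q$ that is a metric on each fiber. By compactness, any two fiber metrics are uniformly equivalent.

A continuous semiflow $\Phi_t$ on $X$ covering $f_t$ is a \emph{fiber contraction} if:
\begin{enumerate}
\item[(C1)] Each $\Phi_t$ is injective.
\item[(C2)] $\Phi_t(X)\subset X^\circ$ for $t>0$.
\item[(C3)] For some fiber metric $d$ and some $\kappa>0$, $d(\Phi_tx,\Phi_tx')\le\e^{-\kappa t}d(x,x')$.
\end{enumerate}
An example is $(b,z)\mapsto(f_tb,\e^{-t}z)$.

\begin{Thm}\label{t:cube}
Any two fiber contractions covering $f_t$ are conjugate by a homeomorphism of $X$ that preserves each fiber.
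\end{Thm}

\subsection{Unknotting}

Let $\Aut$ be the group of homeomorphisms of $X$ that preserve $X^\circ$ and each fiber. A \emph{track} of a homotopy is the path traced by one point.

\begin{Lem}\label{l:unknot}
Let $H_r:X\to X$, $r\in[0,1]$, be a homotopy of maps that all cover the same homeomorphism of $B$. Suppose that $H_0$ and $H_1$ are injective with values in $X^\circ$. Given a fiber metric and $\eta>0$, there is an isotopy $\theta_r\in\Aut$ with $\theta_0=\id$ and $\theta_1H_0=H_1$ so that each track of $\theta$ either has diameter less than $\eta$ or lies in the $\eta$-neighborhood of a track of $H$ in the same fiber.
\end{Lem}

\begin{proof}
We may assume that $H_r$ covers the identity. Identify $Q$ with $[-\infty,\infty]^\NN$ and $Q^\circ$ with $\RR^\NN$. A \emph{shear} in the coordinates $J\subset\NN$ adds to each $z_j$, $j\in J$, a continuous real function of $b$ and the coordinates outside $J$. It lies in $\Aut$ and is joined to the identity by such shears. We first show:

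\smallskip
$(\star)$ If two embeddings $e_0,e_1$ of a compact space in $X^\circ$ have the same $B$-component and the same first $m$ coordinates, then a product of shears in the coordinates $j>m$ takes $e_0$ to $e_1$.
\smallskip

Split $\{j>m\}$ into infinite sets $J$ and $J'$, and split $J$ into infinite sets $J_i$ indexed by $i\in J'$. Let $M_j\ge1$ bound $|z_j|$ on the image of $e_0$. For $j\in J_i$, add $jM_j\arctan z_i$ to $z_j$. On the new image, $\arctan z_i$ is the limit of $z_j/(jM_j)$ along $J_i$. So we may assume that the coordinates outside $J'$, together with $b$, are injective on the image of $e_0$. Likewise, we may assume that those outside $J$ are injective on the image of $e_1$. By Tietze's theorem, a shear in $J'$ now makes the $J'$-coordinates of $e_0$ equal to those of $e_1$. A shear in $J$ then corrects the rest. This proves $(\star)$.

Choose $m$ so that points of a fiber with the same first $m$ coordinates are within $\eta/8$. Define an embedding $\tilde H:X\times[0,1]\to X^\circ$ as follows. It has the same $B$-component as $H$. Its first $m$ coordinates are those of $H$, truncated at $\pm M$. The others are given by any embedding of $X\times[0,1]$ in $\RR^\NN$. For large $M$, $\tilde H$ is within $\eta/4$ of $H$, and the truncation does nothing at $r=0,1$. By $(\star)$, isotopies that fix the first $m$ coordinates take $H_0$ to $\tilde H_0$ and $\tilde H_1$ to $H_1$.

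It remains to move $\tilde H_0$ to $\tilde H_1$. Fix an embedding $e:Q\to\RR^\NN$. By $(\star)$ with $m=0$, some $\sigma\in\Aut$ has $\sigma\tilde H_r(b,z)=(b,r,e(z))$. Let $k_r$ be an isotopy of the line, supported in a small neighborhood of $[0,1]$, with $k_0=\id$ and $k_r(0)=r$. Let $\chi:Q\to[0,1]$ equal one on $e(Q)$ and be supported in a small neighborhood of it. Set
\[
\zeta_r(b,z_1,z')=(b,k_{r\chi(z')}(z_1),z').
\]
Then $\sigma^{-1}\zeta_1\sigma\tilde H_0=\tilde H_1$. If the neighborhoods are small, each nonconstant track of $\sigma^{-1}\zeta_r\sigma$ is within $\eta/4$ of a track of $\tilde H$ in its fiber. Concatenate the three isotopies.
\end{proof}

\subsection{Improving an approximate conjugacy}

Let $\Phi_t$ and $T_t$ be fiber contractions, with metrics $d^*$ and $d$ respectively and a common rate $\kappa$. For $h\in\Aut$, put
\[
\Delta(h)=\sup_{t,x}d(h\Phi_tx,T_thx),\qquad
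\Delta^*(h)=\sup_{t,x}d^*(h^{-1}T_tx,\Phi_th^{-1}x).
\]
Distances between maps are uniform distances.

\begin{Pro}\label{p:improve}
Given $h\in\Aut$ and $\omega>0$, there is $h'\in\Aut$ with $\Delta(h'),\Delta^*(h')\le10\omega$ and
\[
d(h',h)\le\Delta(h)+10\omega,\qquad d^*(h'^{-1},h^{-1})\le\Delta^*(h)+10\omega .
\]
\end{Pro}

\begin{proof}
Conjugating $\Phi$ by $h$ and carrying $d^*$ along, we may assume that $h=\id$. Choose $\delta>0$ so that, for $0\le s\le\delta$, all the paths
\begin{equation}\label{e:path}
r\mapsto T_{rs}\Phi_{(1-r)s}x,\qquad r\in[0,1],
\end{equation}
have diameter less than $\omega/2$ in both metrics. Put $\lambda=\e^{-\kappa\delta}$ and pick $\eta_k>0$ with $2\sum\eta_k\le(1-\lambda)\omega$. Define $\sigma_0=0$ and $\sigma_k=\lambda\sigma_{k-1}+2\eta_k$, so that $\sum\sigma_k\le\omega$. Pick $\epsilon_0>0$ so that points within $\epsilon_0$ in one metric are within $\omega$ in the other.

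{\bf Step 1: Conjugating the time $\delta$ maps.} We construct a path $g_t\in\Aut$, $t\ge0$, with $g_0=\id$ and
\begin{equation}\label{e:gk}
g_{k+1}\Phi_\delta=T_\delta\,g_k\qquad\text{for integers }k\ge0.
\end{equation}
On $[0,1]$, apply Lemma \ref{l:unknot} to \eqref{e:path} with $s=\delta$, so that the tracks have diameter at most $\omega$ in both metrics.

Suppose that $g_t$ is defined up to $t=k\ge1$. By compactness and (C1), we can choose a positive $\epsilon_k\le\min(\eta_k,\epsilon_{k-1}/2)$ so that
\begin{align}
d^*(x,x')<\epsilon_k&\ \Longrightarrow\ d(g_kx,g_kx')<\eta_k,\label{e:a}\\
d^*(\Phi_\delta x,\Phi_\delta x')<\epsilon_k&\ \Longrightarrow\ d^*(x,x')<\epsilon_{k-1}.\label{e:b}
\end{align}
We require the same with $(d^*,d,g_k,\Phi)$ replaced by $(d,d^*,g_k^{-1},T)$. The homotopy $T_\delta g_{k-1+r}$ runs from $g_k\Phi_\delta$ to $T_\delta g_k$. Apply Lemma \ref{l:unknot} to it, with $\eta=\epsilon_k$ and the metric $\max\{d,d^*(g_k^{-1}\cdot,g_k^{-1}\cdot)\}$, and set $g_{k+r}=\theta_rg_k$. This gives \eqref{e:gk}.

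Let $\tau_k(x)=\{g_{k+r}x\,|\,r\in[0,1]\}$ and $\tau_k^*(x)=g_k^{-1}\tau_k(x)$. Let $l_k(x)$ be the larger of the $d$-diameter of $\tau_k(x)$ and the $d^*$-diameter of $\tau_k^*(x)$. Since $g_k^{-1}T_\delta=\Phi_\delta g_{k-1}^{-1}$, for $k\ge1$ either $l_k(x)<\epsilon_k$ or there is $x'$ so that
\begin{equation}\label{e:near}
\begin{aligned}
&\tau_k(x)\text{ is within $d$-distance $\epsilon_k$ of }T_\delta\tau_{k-1}(x'),\\
&\tau^*_k(x)\text{ is within $d^*$-distance $\epsilon_k$ of }\Phi_\delta\tau^*_{k-1}(x').
\end{aligned}
\end{equation}
In the second case $l_k(x)\le\lambda l_{k-1}(x')+2\eta_k$. Hence $l_k\le\lambda^k\omega+\sigma_k$. The number $l_k(x)$ bounds $d(g_{k+1}x,g_kx)$, and it bounds $d^*(g_{k+1}^{-1}y,g_k^{-1}y)$ for $y=g_{k+1}x$. So $g_k$ and $g_k^{-1}$ converge uniformly to a homeomorphism $g$ and its inverse, and $g\Phi_\delta=T_\delta g$.

{\bf Step 2: Where the points move.} A \emph{chain} is a sequence $x_0,\dots,x_k$ with $d^*(x_i,\Phi_\delta x_{i-1})<\epsilon_i$. Let $C_k$ be the set of endpoints $x_k$ of chains, so $C_0=X$. Dropping $x_0$ shows that $C_k\subset C_{k-1}$. By (C3), each $\Phi_s$ maps chains to chains. By \eqref{e:gk} and \eqref{e:a}, every chain satisfies
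\begin{equation}\label{e:chain}
d(g_kx_k,T_{k\delta}x_0)\le\omega,\qquad d^*(x_k,\Phi_{k\delta}x_0)\le\epsilon_0 .
\end{equation}

We need two more facts. First,
\begin{equation}\label{e:back}
\Phi_\delta x\in C_{k+2}\ \Longrightarrow\ x\in C_k .
\end{equation}
Indeed, if $x_0,\dots,x_{k+1},\Phi_\delta x$ is a chain, then \eqref{e:b} gives $d^*(x,x_{k+1})<\epsilon_{k+1}$, so $x_1,\dots,x_k,x$ is a chain. Second,
\begin{equation}\label{e:small}
\tau_k^*(x)\not\subset C_k\ \Longrightarrow\ l_k(x)\le\sigma_k .
\end{equation}
This is vacuous for $k=0$ and follows by induction: in \eqref{e:near}, if $\tau_{k-1}^*(x')\subset C_{k-1}$, then $\tau_k^*(x)\subset C_k$. Since $x\in\tau_k^*(x)$, we conclude that
\begin{equation}\label{e:tail}
x\notin C_{m+j}\ \Longrightarrow\ d(gx,g_mx)\le(j+1)\omega .
\end{equation}

{\bf Step 3: Intermediate times.} Fix $x$ and $s\in[0,\delta]$. If $x\in C_m\setminus C_{m+1}$, then $\Phi_sx\notin C_{m+3}$. Otherwise $\Phi_\delta x\in C_{m+3}$, against \eqref{e:back}. If instead $x$ is in every $C_m$, take $m$ with $d(g,g_m)\le\omega$. In both cases, take a chain $x_0,\dots,x_m=x$ and its image under $\Phi_s$. By \eqref{e:chain} and \eqref{e:tail},
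\[
d(gx,T_{m\delta}x_0)\le3\omega,\qquad d(g\Phi_sx,T_{m\delta}\Phi_sx_0)\le5\omega .
\]
Since $d(\Phi_sx_0,T_sx_0)\le\omega$, we get $d(g\Phi_sx,T_sgx)\le9\omega$. As $g\Phi_\delta=T_\delta g$, this holds for all $s\ge0$. Moreover,
\[
d(gx,x)\le3\omega+d(T_{m\delta}x_0,\Phi_{m\delta}x_0)+d(\Phi_{m\delta}x_0,x)\le\Delta(\id)+4\omega .
\]

The corresponding bounds for $g^{-1}$ follow in the same way from chains for $T_\delta$ and $d$. In \eqref{e:small} one uses $\tau_k$ in place of $\tau_k^*$, together with the fact that $y\in\tau_k(g_{k+1}^{-1}y)$. Finally, $\Delta(g_k)\le\Delta(g)+2d(g_k,g)$, and similarly for $\Delta^*$. So $h'=g_k$ works for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cube}]
Start from the identity and apply Proposition \ref{p:improve} with $\omega=2^{-m}$ at step $m$. The resulting maps and their inverses are uniformly Cauchy. The limit $h$ is a homeomorphism with $\Delta(h)=0$.
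\end{proof}

\section{The dynamics of the normalized flow}\label{s:flow}

Sobolev spaces will have the Gaussian weight, and $\|\cdot\|$ is the $L^2$ norm. Constants depend only on $\Sigma$ and $\alpha$ unless we say otherwise.

We have $|\nabla^kA|\le C_k\rho^{-1-k}$. Integrating $(\Delta-\frac12\langle x,\nabla\cdot\rangle)|x|^2=2n-|x|^2$ against $u^2$ gives
\begin{equation}\label{e:gauss}
\|\rho u\|\le C\|u\|_{W^{1,2}} .
\end{equation}
With the Bochner formula, this shows that $L$ is self-adjoint on $W^{2,2}$ with discrete spectrum. Closed balls of $E$ are compact in $C^2_{loc}$, and on them this topology agrees with those of $L^2$ and $W^{2,2}$.

The set where $|A|$ is maximal is compact and $A\not\equiv0$. So no nontrivial element of the group $\cG_0$ generated by translations and dilations preserves $\Sigma$. In particular, $\dim\cg=n+2$.

\subsection{The graph equation}

Put $B=\id+u\nabla\nn$. The vector $\nn-B^{-1}\nabla u$ is normal to $\Sigma_u$. Thus, moving $\Sigma_u$ with velocity $Y$ changes $u$ at the rate $\langle Y,\nn-B^{-1}\nabla u\rangle$. For a translation, this rate is
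\[
\cT_\vv(u)=\langle\vv,\nn\rangle-\langle\vv,B^{-1}\nabla u\rangle\in C^{1,\alpha}_0 .
\]
Since $\nabla_{x^T}\nn=2\nabla H$, the rate for the field $x/2$ is
\[
H+\tfrac12u-\tfrac12\langle x,\nabla u\rangle+u\langle B^{-1}\nabla H,\nabla u\rangle .
\]
For the mean curvature vector, it is a quasilinear operator $\cH(u)$ with $\cH(0)=-H$ and linearization $\Delta+|A|^2$. Its principal coefficient $g_u^{-1}$ is the inverse of $B^2+du\otimes du$. On a ball of radius comparable to $\rho$, scaled to unit size, $\Sigma$ has uniformly bounded geometry. Hence $\cH:E\to C^{0,\alpha}_{-1}$ is analytic near $0$.

Adding the last two rates, rescaled MCF is
\[
u_t=\cM u=Lu+\cQ(u),
\]
where $\cQ:E\to C^{0,\alpha}_{-1}$ is analytic and vanishes to second order at $0$. Equation \eqref{e:norm} is $u_t=\cM u+\ell\,\cH(u)+\cT_\vv(u)$. The condition $P_\cg u_t=-P_\cg u$ is a linear system for $(\ell,\vv)$ that is invertible at $u=0$. So it has a unique solution for small $u$.

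Let $\hL$ equal $L$ on $\cg^\perp$ and $-1$ on $\cg$. The normalized flow is $u_t=\hL u+\cN(u)$, where
\[
\cN(u)=(1-P_\cg)\big[\cQ(u)+\ell(\cH(u)-\cH(0))+\cT_\vv(u)-\cT_\vv(0)\big].
\]
Let $E'=C^{0,\alpha}_{-1}+C^{1,\alpha}_0$, with unit ball the sum of the two unit balls. It consists of bounded functions and contains $\cg$ and $C_c^\infty$.

\begin{Lem}\label{l:N}
Suppose that $\|u\|_E,\|u'\|_E\le r$ with $r$ small, and let $w=u-u'$. Then $|\ell|+|\vv|\le Cr$, $\|\cN(u)\|_{E'}\le C\|u\|_E^2$, and $(\ell,\vv)$ is a Lipschitz function of $u$ in the $W^{1,2}$ norm. Moreover,
\begin{equation}\label{e:diff}
\cN(u)-\cN(u')=\sigma^{ij}\nabla_{ij}w+R,
\end{equation}
where $\sigma=(1+\ell)g_u^{-1}-g^{-1}$ satisfies $|\sigma|+\rho|\nabla\sigma|\le Cr$, and
\[
|R|\le Cr\,(|w|+|\nabla w|+\|w\|_{W^{1,2}}).
\]
Consequently, \eqref{e:diff} has $L^2$ norm at most $Cr\|w\|_{W^{2,2}}$, and its inner product with $\phi$ is at most $Cr\|w\|_{W^{1,2}}\|\phi\|_{W^{1,2}}$. The $L^2$ bound also holds for $\cQ$.
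\end{Lem}

\begin{proof}
The first two bounds follow from the mapping properties above. By the mean value theorem,
\[
\cQ(u)-\cQ(u')=(g_u^{-1}-g^{-1})^{ij}\nabla_{ij}w+O(r)(|w|+|\nabla w|),
\]
with analogous formulas for $\cH$ and $\cT_\vv$. If $|\sigma|+|\nabla\sigma|\le Cr$, then an integration by parts and \eqref{e:gauss} bound $\langle\sigma^{ij}\nabla_{ij}w,\phi\rangle$ by $Cr\|\nabla w\|\,\|\phi\|_{W^{1,2}}$. Taking $\phi\in\cg$ shows that the coefficients of the system for $(\ell,\vv)$ are Lipschitz in $W^{1,2}$. It also shows that the terms produced by $P_\cg$ can be put into $R$. The remaining claims follow.
\end{proof}

Differentiation shows that a normalized flow $u(t)$ gives the MCF
\begin{equation}\label{e:MCF}
M_{\tau(t)}=\e^{-t/2}\,\Sigma_{u(t)}-\int_0^t\e^{-s/2}\vv\,ds,\qquad
\tau(t)=\int_0^t(1+\ell)\e^{-s}ds .
\end{equation}
We also note the following. If $\Sigma'$ is a shrinker, $\Sigma_u=\lambda\Sigma'+p$ and $P_\cg u=0$, then
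\begin{equation}\label{e:rest}
u\text{ is a rest point, with }(\ell,\vv)=(\lambda^2-1,-p/2).
\end{equation}
Indeed, this choice makes \eqref{e:norm} vanish, so it solves the linear system.

\subsection{An invariant cube}

Let $V_+$ be the span of the eigenfunctions of $\hL$ with positive eigenvalues, so $\dim V_+=I$. Put $V_0=\ker L$ and $V=V_+\oplus V_0$, with orthogonal projections $P_+,P_0,P$. The next estimate is proved in the appendix.

\begin{Pro}\label{p:lin}
{\rm(a)} Let $y_0\in E\cap V^\perp$. Let $f:[0,\infty)\to V^\perp$ be measurable in $L^2$ and bounded in $E'$. Then
\begin{equation}\label{e:duh}
y(t)=\e^{t\hL}y_0+\int_0^t\e^{(t-s)\hL}f(s)\,ds
\end{equation}
satisfies $\|y(t)\|_E\le C(\|y_0\|_E+\sup\|f\|_{E'})$ for all $t\ge0$.

{\rm(b)} If $y\in W^{2,2}$ and $Ly\in E'$, then $\|y\|_E\le C(\|y\|+\|Ly\|_{E'})$.
\end{Pro}

Let $K$ be the $L^2$-closed convex hull of all the values \eqref{e:duh} with $t\ge0$, $\|y_0\|_E\le1$ and $\|f\|_{E'}\le1$.

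\begin{Lem}\label{l:K}
$K$ is compact in $L^2$, is bounded in $E$, and contains the unit ball of $E\cap V^\perp$. If $y_0\in K$ and $\|f\|_{E'}\le1$, then \eqref{e:duh} stays in $K$. Finally, there is a homeomorphism $K\to Q$ that takes $K\cap C^3_{loc}$ into $Q^\circ$.
\end{Lem}

\begin{proof}
The first claims follow from Proposition \ref{p:lin}. The map $y_0\mapsto y(t)$ is affine and continuous. It preserves the generating set of $K$, since sources can be concatenated. Hence it preserves $K$.

For the last claim, we use two classical theorems; see \cite{BP}, \cite{vM}. A closed subset of a compact space is a \emph{Z-set} if the identity is a uniform limit of maps into its complement. Keller's theorem says that an infinite dimensional compact convex subset of Hilbert space is homeomorphic to $Q$. Anderson's theorem says that any countable union of Z-sets in $Q$ is carried into $Q^\circ$ by some homeomorphism of $Q$.

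Fix a small ball in $\Sigma$. Let $Z_m$ be the set of $y\in K$ whose Hessian is $m$-Lipschitz on it, and pick $w\in K$ in no $Z_m$. The maps $y\mapsto(1-\delta)\e^{\delta\hL}y+\delta w$ send $K$ to itself and converge uniformly to the identity as $\delta\to0$. They miss $Z_m$, since $\e^{\delta\hL}y$ is smooth. So each $Z_m$ is a Z-set, and their union contains $K\cap C^3_{loc}$.
\end{proof}

\subsection{The truncated flow}

Elements of $V$ need not lie in $E'$, so we replace them by compactly supported functions. Fix a linear map $\iota:V\to C_c^\infty(\Sigma)$ with $P\iota=\id$, and put $\Pi=1-\iota P$. For small $r>0$, write
\[
u=\sqrt r\,\iota a+y,\qquad a\in V,\quad y=\Pi u\in V^\perp .
\]
Let $\chi(a)=\chi_0(|a|/r)$, where $\chi_0$ is a fixed cutoff that is one on $[0,1]$ and zero on $[2,\infty)$. On $\cP=V\times rK$, consider
\begin{equation}\label{e:trunc}
\begin{aligned}
a_t&=La+\cA,&\cA&=\chi(a)\,r^{-1/2}P\cN(u),\\
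y_t&=\hL y+\cB,&\cB&=\chi(a)\,\Pi\big(\sqrt r\,\hL\iota a+\cN(u)\big).
\end{aligned}
\end{equation}
Where $|a|\le r$, this is the normalized flow. We write it as $U_t=\Lambda U+\cF(U)$, with $U=(a,y)$.

Set $\|y\|_k=\|(-\hL)^{k/2}y\|$ and $\|U\|_k=|a|+\|y\|_k$. For $k\le2$, $\|y\|_k$ is equivalent to the $W^{k,2}$ norm. With $\epsilon=C\sqrt r$, Lemma \ref{l:N} gives on $\cP$
\begin{equation}\label{e:F}
\begin{gathered}
|\cA|+\|\cB\|_{E'}\le\epsilon r,\qquad
|\cA(U)-\cA(U')|\le\epsilon\|U-U'\|_1,\\
\|\cF(U)-\cF(U')\|_0\le\epsilon\|U-U'\|_2 .
\end{gathered}
\end{equation}

Suppose that $\nu$ is not an eigenvalue of $\Lambda$, and put $\|U\|_{\nu,k}^2=\int\e^{-2\nu t}\|U(t)\|_k^2\,dt$. Let $G_\nu g$ solve $U_t=\Lambda U+g$ on $\RR$, where the modes with eigenvalue below $\nu$ are integrated from $-\infty$ and the others from $+\infty$. Young's inequality on each mode gives
\begin{equation}\label{e:green}
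\|G_\nu g\|_{\nu,2}+\sup_t\e^{-\nu t}\|G_\nu g(t)\|_1\le C_\nu\|g\|_{\nu,0}.
\end{equation}
Below, sources given on a half-line are extended by zero.

Fix $\nu>0$ above the spectrum. The map $U\mapsto\e^{t\Lambda}U_0+G_\nu\cF(U)$ acts on the measurable paths $[0,\infty)\to\cP$ with $\|U\|_{\nu,2}<\infty$. It keeps $y$ in $rK$ by Lemma \ref{l:K}. For small $r$, it is a contraction by \eqref{e:F} and \eqref{e:green}. Thus \eqref{e:trunc} has a unique solution in $\cP$, which is continuous in $t$ and depends on $U_0$ in a Lipschitz way in $\|\cdot\|_1$. This defines a continuous semiflow $\Psi_t$ on $\cP$.

\begin{Lem}\label{l:inj}
For $t>0$, $\Psi_t$ is injective and its $y$-component lies in $C^3_{loc}$.
\end{Lem}

\begin{proof}
Constants here may depend on $r$ and on a time interval $[t_0,t_1]\subset(0,\infty)$. Put $Z=x^T/2$ and $D_t=\partial_t+\nabla_Z$. The derivatives of $Z$ are bounded. The equation for $y$ has the form $D_ty=\gamma^{ij}\nabla_{ij}y+(\text{lower order})$, with $\gamma=g^{-1}+\chi\sigma$. Here $\gamma$ and the lower order terms are smooth functions of $x,y,\nabla y$ and of finitely many bounded continuous functions of $t$.

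Work in unit balls carried by the flow of $Z$. The difference quotients of $y$ are bounded solutions of uniformly parabolic equations whose coefficients and sources are uniformly $C^\alpha$ in space. The interior Schauder estimate in the space variables requires no H\"older continuity in time (\cite{Br}, \cite{Li}). It gives $y\in C^{3}_{loc}$ and $|\nabla^3y|\le C$ on $[t_0,t_1]$. By the equation, $D_t\nabla y$ is bounded and $y$ is Lipschitz in $t$ with values in $W^{1,2}$. Hence $\chi$ and $\chi\ell$ are Lipschitz in $t$, and $D_t\gamma$ is bounded.

For injectivity, we use the logarithmic convexity argument of \cite{LM}. Let $\omega=(e,w)$ be the difference of two solutions. By \eqref{e:diff} and \eqref{e:F},
\[
|e_t|+|D_tw-\gamma^{ij}\nabla_{ij}w|\le C(|w|+|\nabla w|+|e|+\|w\|_{W^{1,2}}).
\]
Use the measure $\rho^{-n-3}$, which dominates a multiple of the Gaussian, and set
\[
m=|\omega|^2=|e|^2+\int w^2\rho^{-n-3},\qquad
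J=m+\int\gamma(\nabla w,\nabla w)\,\rho^{-n-3}.
\]
Let $\mathcal S$ be the symmetric operator with $J=\langle\mathcal S\omega,\omega\rangle$. Then $D_t\omega=-\mathcal S\omega+R$ with $|R|^2\le CJ$. The flow of $Z$ changes the metric and the measure at a bounded rate, so
\[
m'=2\langle D_t\omega,\omega\rangle+O(m),\qquad J'=2\langle D_t\omega,\mathcal S\omega\rangle+O(J).
\]
While $m>0$, the quotient $q=J/m\ge1$ therefore satisfies
\[
q'\le\frac2m\Big(-|\mathcal S\omega-q\omega|^2+\langle R,\mathcal S\omega-q\omega\rangle\Big)+Cq\le Cq ,
\]
and $(\log m)'\ge-Cq$. So $m(t_1)=0$ forces $m(t_0)=0$. Now let $t_0\to0$.
\end{proof}

\section{The normal form}\label{s:fol}

We next fiber $\cP$ over $V$, by the Lyapunov--Perron method. Fix $\beta>0$ so that $\Lambda$ has no nonzero eigenvalue in $[-2\beta,2\beta]$. Write $U\sim U'$ if $\|\Psi_tU-\Psi_tU'\|_{-\beta,2}<\infty$ on $[0,\infty)$. This is an equivalence relation preserved by the semiflow. We call its classes \emph{leaves}.

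\begin{Lem}\label{l:graphs}
For small $r$, each of the following is the graph of a map with Lipschitz constant $C\epsilon$ for the norm $\|\cdot\|_1$:
\begin{enumerate}
\item The set of points whose forward orbit has $P_+a$ bounded. Here $P_+a=\psi(P_0a,y)$, with $\psi$ defined on $V_0\times rK$.
\item The set of points with a backward orbit in $\cP$. Here $y=\Theta(a)$, with $\Theta$ defined on $V$.
\item Each leaf. Here $a$ is a function of $y\in rK$.
\end{enumerate}
Moreover, the relation $\sim$ is closed.
\end{Lem}

\begin{proof}
Since $\cF$ is bounded, variation of constants shows that the orbits in question are exactly the solutions, with values in $\cP$, of
\begin{align*}
U&=\e^{t\Lambda}(c,y_0)+G_\beta\cF(U),&&t\ge0,\ c\in V_0,\\
U&=\e^{t\Lambda}(a_0,0)+G_{-\beta}\cF(U),&&t\le0,\\
U&=\bar U+\e^{t\Lambda}(0,y_0-\bar y(0))+G_{-\beta}\big(\cF(U)-\cF(\bar U)\big),&&t\ge0 .
\end{align*}
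In the last line, $\bar U$ is a given orbit in the leaf. The norms that must be finite are $\|U\|_{\beta,2}$, $\|U\|_{-\beta,2}$ and $\|U-\bar U\|_{-\beta,2}$, respectively.

In each case the $y$-component of the right side is \eqref{e:duh} with $f=\cB(U)$, or a limit of such expressions. So it lies in $rK$. By \eqref{e:F} and \eqref{e:green}, each right side is a contraction. The fixed point is a Lipschitz function of the data, measured in $\|\cdot\|_1$. The component of $U(0)$ that is not prescribed comes from the $G$ term, and this gives the constant $C\epsilon$.

Finally, $U\sim U'$ implies $\|\Psi_tU-\Psi_tU'\|_{-\beta,2}\le Cr$. This condition is closed by Fatou's lemma.
\end{proof}

We will use the finite dimensional reduction principle of Shoshitaishvili and Palmer (\cite{Pa}, \cite{KP}) in the following form. Let $g:V\to V$ be bounded, with $g(0)=0$ and sufficiently small Lipschitz constant. Then the orbits of $b'=Lb+g(b)$ whose $V_+$-component is bounded for $t\ge0$ fill a Lipschitz graph over $V_0$. Let $\varphi_t$ be the flow induced on $V_0$ by this graph. There is a homeomorphism $V\to V_+\times V_0$ that sends the point of the graph over $c$ to $(0,c)$ and conjugates the flow to $\e^{tL}\times\varphi_t$. After a further homeomorphism of $V_+$, we may replace $\e^{tL}$ by $\e^t$.

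\begin{proof}[Proof of Theorem \ref{t:main}]
The graph of $\Theta$ is invariant. It carries the flow $f_t$ of
\[
b'=Lb+\cA(b,\Theta(b))
\]
on $V$, to which the reduction principle applies by \eqref{e:F}. By the contraction mapping theorem, the leaf through $U=(a,y)$ meets this graph in exactly one point, $(\pi(U),\Theta(\pi(U)))$. We have $\pi\Psi_t=f_t\pi$ and $|\pi(U)-a|\le C\epsilon r$. Since $\sim$ is closed, $\pi$ is continuous. Thus $(\pi,y):\cP\to V\times rK$ is a proper continuous bijection, and hence a homeomorphism.

Use $(b,y)=(\pi,y)$ as coordinates. For bounded $t$ and large $|b|$, the cutoff vanishes along the orbit, so $y$ evolves by $\e^{t\hL}$. Therefore the semiflow extends continuously to $B\times rK$, where $B=V\cup\{\infty\}$, acting by $\e^{t\hL}$ on the new fiber.

Identify $rK$ with $Q$ by Lemma \ref{l:K}. Lemma \ref{l:inj} gives (C1) and (C2). For (C3), let $(e,w)$ be the difference of two orbits in the same leaf. Then $|e|\le C\epsilon\|w\|_1$ at all times, so
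\[
\tfrac12\,\partial_t\|w\|_1^2\le-\|w\|_2^2+\epsilon(|e|+\|w\|_2)\|w\|_2\le-\tfrac12\|w\|_2^2\le-\beta\|w\|_1^2 .
\]
By Theorem \ref{t:cube}, $\Psi_t$ is conjugate over $f_t$ to $(f_t,\e^{-t})$. Together with the reduction principle, this gives a homeomorphism
\[
h:\cP\to\RR^I\times\RR^N\times Q
\]
that takes $\Psi_t$ to \eqref{e:model}. It sends $0$ to $0$, the only rest point in that fiber.

Choose $D^I$ and $D^N$ so small that $|\pi|\le r/2$ on $\cU=h^{-1}(D^I\times D^N\times Q)$. Then $|a|\le r$ on $\cU$, so $\Psi_t$ is the normalized flow there. The set $\cU$ is compact and lies in a ball of radius $Cr$ in $E$. It is a neighborhood of $0$ in $E$ by Lemma \ref{l:K} and the continuity of $\pi$.

Suppose that $\Sigma$ is integrable. Translate and dilate the shrinkers of the given family, and apply $(P_\cg,P_0)$ to their graph functions. This defines a $C^1$ map of $n+2+N$ parameters, with invertible derivative at $\Sigma$. By the inverse function theorem and \eqref{e:rest}, every small element of $V_0$ is $P_0a$ for some rest point. Rest points lie on the graph of $\Theta$ and have bounded orbits. So $\varphi_t$ fixes a neighborhood of $0$, and we take $D^N$ inside it.
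\end{proof}

Since $(f_t,\e^{t\hL})$ is also a fiber contraction, the factor $\e^{-t}$ on $Q$ may be replaced by the linearized flow on $rK$.

\section{Hypersurfaces modulo translations, dilations and rotations}\label{s:group}

A flow could conceivably leave $\cU$ just by rotating. To rule this out, we need a \L ojasiewicz inequality. We follow Simon's method \cite{Si}, which was applied to closed shrinkers by Schulze \cite{Sc} and to conical ones by Chodosh--Schulze \cite{CS}. We give the proof because our conical function space differs from theirs. Put
\[
D(u)=\int_{\Sigma_u}\big(H-\tfrac12\langle x,\nn\rangle\big)^2\e^{-|x|^2/4}.
\]

\begin{Lem}\label{l:loj}
There are $\delta>0$ and $\gamma\in(\frac12,1)$ so that $|F(\Sigma_u)-F(\Sigma)|\le C\,D(u)^\gamma$ whenever $\|u\|_E\le\delta$.
\end{Lem}

\begin{proof}
The operator $L+\iota P_0:W^{2,2}\to L^2$ is injective and Fredholm of index zero, so it is invertible. By Proposition \ref{p:lin}(b), it is also an isomorphism from $\{u\in E\,|\,Lu\in E'\}$, with the graph norm, onto $E'$. The analytic inverse function theorem gives $u_c\in E$, analytic in small $c\in V_0$, with $\cM u_c+\iota P_0u_c=\iota c$.

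On $\Sigma_u$ we have $|x+u\nn|^2=|x|^2+4Hu+u^2$, with $|Hu|\le C\delta$ and $u^2\le\delta^2\rho^2$. It follows that $F(\Sigma_{u_c})$ is analytic in $c$, and that the first variation of $F$ at $u$ in the direction $w$ is at most $C\|\cM u\|\,\|w\|$.

Given $u$, take $c=P_0u$. Then
\[
(L+\iota P_0)(u-u_c)+\cQ(u)-\cQ(u_c)=\cM u ,
\]
so Lemma \ref{l:N} gives $\|u-u_c\|_{W^{2,2}}\le C\|\cM u\|$. Thus $\|\cM u'\|\le C\|\cM u\|$ for $u'$ on the segment from $u$ to $u_c$. Hence
\[
|F(\Sigma_u)-F(\Sigma_{u_c})|\le C\|\cM u\|^2,\qquad|\nabla_cF(\Sigma_{u_c})|\le C\|\cM u\| .
\]
The finite dimensional \L ojasiewicz inequality now gives $p\in(1,2)$, independent of $\delta$, with $|F(\Sigma_u)-F(\Sigma)|\le C\|\cM u\|^p$.

Finally, $D(u)$ bounds a multiple of $\int_\Sigma(\cM u)^2\e^{-(1+\delta^2)|x|^2/4}$, and $|\cM u|\le C\rho$. H\"older's inequality gives $\|\cM u\|^2\le CD(u)^{1-2\delta^2}$. Choose $\delta$ so that $p(1-2\delta^2)>1$.
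\end{proof}

Along rescaled MCF, $F'=-D$. So, for a rescaled flow that stays in the $\delta$-ball and a compact $\Omega\subset\Sigma$,
\begin{equation}\label{e:length}
\int_{t_0}^{t_1}\|u_t\|_{L^2(\Omega)}\le C_\Omega\int_{t_0}^{t_1}D^{1/2}\le C_\Omega\sum_{j=0,1}|F(\Sigma_{u(t_j)})-F(\Sigma)|^{1-\frac1{2\gamma}} .
\end{equation}

Take $r$ small compared with $\delta$, and small enough that
\begin{equation}\label{e:slice}
u\in\cU,\quad P_\cg u=0,\quad\Sigma_u\in\cG_0\Sigma\quad\Longrightarrow\quad u=0 .
\end{equation}
To see that this is possible, note that on any small graph the maximum of $|A|$ lies between fixed positive constants and is attained in a fixed ball. So the elements of $\cG$ that carry one small graph to another form a precompact set. Since $\cG_0$ acts freely on the orbit of $\Sigma$, the element of $\cG_0$ in \eqref{e:slice} tends to the identity as $r\to0$. Near the identity, $P_\cg$ is injective on this orbit, by the inverse function theorem.

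Let $u(t)$ be an orbit segment in $\cU$. A rescaling of the MCF \eqref{e:MCF} about a point of space-time is \emph{adapted} if its slices have the form
\[
(1+O(r))\,\Sigma_{u(t)}+O(r).
\]
These slices are graphs of norm $O(r)$, so \eqref{e:length} applies to them. Since $\ell,\vv=O(r)$, formula \eqref{e:MCF} gives two examples:
\begin{itemize}
\item On $[0,t_1]$, given $|\lambda-1|+|p|=O(r)$, the rescaling whose last slice is $\lambda^{-1}(\Sigma_{u(t_1)}-p)$ is adapted.
\item On $[0,\infty)$, the rescaling about $x_0=-\int_0^\infty\e^{-s/2}\vv\,ds$ at time $\tau(\infty)$ is adapted.
\end{itemize}
In the second case, $D\to0$ along a sequence of times. By Lemma \ref{l:loj}, $F$ then decreases to $F(\Sigma)$.

\begin{Lem}\label{l:nodrift}
Let $u_i:[0,t_i]\to\cU$ be orbit segments with $\|u_i(0)\|_E\to0$. Suppose that they have adapted rescalings whose last slices satisfy $\liminf F\ge F(\Sigma)$. Then $u_i(t_i)\to0$ in $L^2$.
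\end{Lem}

\begin{proof}
Pass to a subsequence so that $u_i(t_i)\to u_*\in\cU$, and so that the first and last slices converge. The limits are $g\Sigma$ and $g'\Sigma_{u_*}$ with $g,g'\in\cG_0$. By \cite[Section 7]{CM1}, $F(g\Sigma)\le F(\Sigma)$. As $F$ decreases, it tends to $F(\Sigma)$ at both ends. By \eqref{e:length}, $g\Sigma=g'\Sigma_{u_*}$. Also $P_\cg u_i(t_i)=\e^{-t_i}P_\cg u_i(0)\to0$. So $u_*=0$ by \eqref{e:slice}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:W}]
By Theorem \ref{t:main}, the set of points whose orbit never leaves $\cU$ is $W_0=h^{-1}(\{0\}\times S\times Q)$.

We first show that, if $\cO$ is a small enough ball, then every flow from $\cO\setminus W_0$ leaves the $\cG$-orbit of $\cO$. Suppose not. Then there are orbits $u_i$ with $\|u_i(0)\|_E\to0$ and first exit times $t_i$ from $\cU$, so that
\[
\Sigma_{u_i(t_i)}=g_i\Sigma_{v_i},\qquad g_i\in\cG,\quad\|v_i\|_E\to0 .
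\]
After passing to a subsequence, $u_i(t_i)\to u_*$ and $g_i$ converges. The $(\xi,c)$-coordinates of $u_*$ lie on the boundary of $D^I\times D^N$, so $u_*\ne0$. On the other hand, $P_\cg u_*=0$ and $\Sigma_{u_*}=\lambda R\Sigma+p$ with $R$ orthogonal. By \eqref{e:rest}, $|\lambda-1|+|p|=O(r)$. The adapted rescalings with last slices $\lambda^{-1}(\Sigma_{u_i(t_i)}-p)$ have $F\to F(R\Sigma)=F(\Sigma)$ there. Lemma \ref{l:nodrift} gives $u_*=0$, a contradiction.

Conversely, let $u_i(0)\in W_0$ tend to $0$ in $E$. Lemma \ref{l:nodrift} applies to any times $t_i$, using the second example above. Hence $\sup_t|a_i(t)|\to0$. Proposition \ref{p:lin} and Lemma \ref{l:N} give
\[
\sup_t\|y_i\|_E\le C\|y_i(0)\|_E+C\sup_t|a_i|+Cr\sup_t\|y_i\|_E ,
\]
so $\sup_t\|u_i(t)\|_E\to0$. Thus, if $\cO'\subset\cO$ is small enough, orbits from $\cO'\cap W_0$ stay in $\cO$.

For such an orbit, \eqref{e:MCF} and the bound $|A|\le C/\rho$ on $\Sigma_{u(t)}$ show that the curvature blows up at time $\tau(\infty)$, and only at $x_0$. So the orbit accounts for the MCF up to its first singular time. This proves (1). By \eqref{e:length}, the rescaled flow about this singular point converges in $C^2_{loc}$. The limit is a graph with $D=0$, which proves (4).

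For (2), take $E_1=\iota V_+$ and $E_2=\iota V_0\oplus(E\cap V^\perp)$. Since $\pi-a$ is bounded, $P_+a$ stays bounded along an orbit exactly when $\xi=0$. So $\{\xi=0\}$ is the graph of $\psi$ from Lemma \ref{l:graphs}. The map $\psi$ is Lipschitz in the norm of $E$, and $\psi(0)=0$. We may therefore take $\cO'$ to be a product of balls, with the graph over $\cO_2$ contained in $\cO'$. Since $0\in S$, the set $W_0$ contains the leaf through $0$, which is a Lipschitz graph of codimension $I+N$. Finally, if $\Sigma$ is integrable, then $S=D^N$, and (3) follows.
\end{proof}

\appendix

\section{The linear estimate}

\begin{proof}[Proof of Proposition \ref{p:lin}]
We start with (a), normalizing the sum on the right to be one. By approximation, we may assume that $f$ is a step function in $t$. Since $\hL$ is negative definite on $V^\perp$, $\|y(t)\|\le C$. Thus $\hL y-Ly$ is a bounded element of $\cg$, and
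\[
y_t=Ly+f_1+f_2 ,
\]
with $f_1$ bounded in $C^{1,\alpha}_0$ and $f_2$ bounded in $C^{0,\alpha}_{-1}$.

{\bf The height bound.} Local parabolic estimates bound $|y|$ on each compact set, uniformly in $t$. On the ends, $L(|x|-1)=-\frac12+O(|x|^{-1})$. So, for large $R$ and $C$, the function $C(|x|-1)$ is a supersolution on $\{|x|\ge R\}$ that exceeds $|y|$ on the parabolic boundary. The positive part of $\pm y-C(|x|-1)$ lies in $W^{1,2}$ and starts at zero. It vanishes by the energy inequality and Gronwall's lemma. Hence $|y|\le C\rho$.

{\bf The derivative bound.} Fix $(x_0,t_0)$, and put $\rho_0=\rho(x_0)$ and $s=-\rho_0^{-2}\e^{t_0-t}$. On the MCF $\sqrt{-s}\,\Sigma$, the function $\tilde y(\sqrt{-s}\,x,s)=\sqrt{-s}\,y(x,t)$ solves
\[
\partial_s\tilde y=\Delta\tilde y+|A|^2\tilde y+\tilde f_1+\tilde f_2,\qquad\tilde f_j=(-s)^{-1/2}f_j .
\]
The point $(x_0,t_0)$ becomes $(x_0/\rho_0,s_0)$ with $s_0=-\rho_0^{-2}$, where $|x|^2-s=1$. In a backward parabolic neighborhood of fixed size, $|x|^2-s$ is comparable to one. There the flow has uniformly bounded geometry, and the weighted norms become ordinary ones. So $|\tilde y|\le C$ and
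\[
\|\tilde f_j(s)\|_{C^{2-j,\alpha}}\le C(s_0-s)^{j/2-1},\qquad j=1,2 ,
\]
where for $j=1$ we used $-s\ge s_0-s$. If the neighborhood reaches $t=0$, the initial values are bounded in $C^{2,\alpha}$. We must bound $\tilde y(s_0)$ in $C^{2,\alpha}$ near the center.

In a chart, extend the operator to a smooth uniformly parabolic operator on $\RR^n$, and cut off the sources and any initial values. The solution operator over a time $\sigma$ preserves H\"older spaces and gains $k$ derivatives with norm at most $C\sigma^{-k/2}$. In particular, the initial values contribute a bounded term in $C^{2,\alpha}$.

Given $\tau\in(0,1)$, split the Duhamel integral of $\tilde f_j$ at time $s_0-\tau$. The later part is at most $C\tau^{j/2}$ in $C^{2-j,\alpha}$. The earlier part is at most
\[
C\int_\tau^\infty\sigma^{-j}\sigma^{j/2-1}\,d\sigma=C\tau^{-j/2}
\]
in $C^{2+j,\alpha}$. Since $(C^{2-j,\alpha},C^{2+j,\alpha})_{1/2,\infty}=C^{2,\alpha}$, see \cite{Lun}, the integral is bounded in $C^{2,\alpha}$. After subtracting these terms, what remains of $\tilde y$ is a bounded solution of the homogeneous equation near the center, with zero initial values if $t=0$ is reached. Interior estimates bound it in $C^{2,\alpha}$. This proves (a).

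For (b), the same barrier gives the height bound. Indeed, by \eqref{e:gauss}, $L$ is negative definite on functions supported in $\{|x|\ge R\}$ when $R$ is large, so the maximum principle holds there in $W^{1,2}$. The derivative bound follows by regarding $y$ as a solution that is independent of time.
\end{proof}

\end{document}
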